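# Totally geodesic subvarieties of negatively curved Kähler manifolds and Hodge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact Kähler manifold of negative sectional curvature, or a complete one of finite volume whose curvature is negatively pinched and has bounded derivatives. We show that $X$ has only finitely many maximal complex totally geodesic subvarieties, unless it is an arithmetic ball quotient with its symmetric metric. This removes the assumption of local symmetry from the finiteness theorem of Baldi–Ullmo. The subvarieties may have any dimension, and the metric need only be smooth. The main step is a Ratner-type classification of invariant measures, obtained by putting a Hodge structure on Jacobi fields.

## 1. Introduction

### 1.1. Motivation

Let $\Gamma\subset \mathrm{PU}(1,n)$, $n>1$, be a non-arithmetic lattice. Baldi and Ullmo [BU, Theorem 1.2.1] proved that $\Gamma\backslash\mathbb B^n$ has finitely many maximal complex totally geodesic subvarieties. Bader, Fisher, Miller and Stover [BFMS] obtained this independently, and treated real submanifolds as well. Baldi and Urbanik [BUr] then gave an algorithm computing these subvarieties for Deligne–Mostow lattices, and Hu and Zhang [HZ] bounded their number linearly in the volume.

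All these results start from a locally symmetric space. However, negatively curved Kähler manifolds which are not ball quotients exist in every dimension $n>1$ [MS, De, ST], and some are Kähler–Einstein [GH]. One may ask whether an abundance of totally geodesic subvarieties forces the symmetry itself.

In Riemannian geometry, Filip, Fisher and Lowe [FFL] proved that a closed negatively curved *real-analytic* manifold of dimension at least three with infinitely many closed totally geodesic *real hypersurfaces* is hyperbolic. They raised the problems of smooth metrics and of higher codimension. We solve both problems for complex submanifolds of Kähler manifolds.

### 1.2. Main results

We call a connected Kähler manifold $X$, with a $C^\infty$ metric, *admissible* if:

- it is complete and has finite volume;
- its sectional curvature is bounded above by a negative constant;
- its curvature tensor $R$ and each derivative $\nabla^jR$ are bounded.

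Compact Kähler manifolds of negative sectional curvature are admissible. So are all ball quotients by torsion-free lattices.

A *totally geodesic subvariety* of $X$ is the image of a holomorphic, isometric, totally geodesic immersion of a complete connected manifold of finite volume and positive dimension. It is *strict* if it differs from $X$, and *maximal* if it is maximal among the strict ones. For ball quotients these are the notions of [BU]; see §§3.4 and 5.3 there.

**Theorem 1.2.1.** *If an admissible Kähler manifold $X$ contains infinitely many maximal totally geodesic subvarieties, then, up to scaling the metric, $X$ is holomorphically isometric to $\Gamma\backslash\mathbb B^n$ for an arithmetic lattice $\Gamma\subset\mathrm{PU}(1,n)$.*

Thus finiteness holds for every negatively curved Kähler metric on the manifolds of Mostow–Siu, Deraux and Stover–Toledo. It also holds for every non-symmetric admissible metric on a ball quotient. The new assertion is that $X$ is a ball quotient; arithmeticity is then quoted from [BU]. Our second result is of André–Oort type.

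**Theorem 1.2.2.** *Let $X$ be admissible.*

1. *Let $(Y_i)$ be a sequence of strict totally geodesic subvarieties, with only finitely many terms inside any given strict totally geodesic subvariety. Then $X$ is an arithmetic ball quotient, and the normalised volume measures of the $Y_i$ converge to that of $X$.*
2. *The closure, in the usual topology, of the union of any family of totally geodesic subvarieties is a finite union of totally geodesic subvarieties. Each of these is a member of the family or an immersed arithmetic ball quotient.*

Non-positive curvature would not suffice, as the fibres of a product of two curves show. Our proof is not effective, and we do not know whether negative bisectional curvature is enough.

### 1.3. Strategy

Let $Z_k$ be the set of unitary $k$-frames tangent to a complete totally geodesic complex submanifold of dimension $k$, closed or not. A measure on $Z_k$ is *invariant* if it is preserved by $\mathrm U(k)$ and by the frame flow. Following the scheme of Mozes and Shah [MSh], we deduce the main results from a classification of such measures.

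**Theorem 1.3.1.** *Let $X$ be admissible and let $\mu$ be an ergodic invariant probability measure on $Z_k$. There is a totally geodesic subvariety $S$ such that $\mu$ is carried by frames tangent to $S$ and projects to the normalised Liouville measure of $T^1S$. If $\dim S>k$, then $S$ has constant holomorphic sectional curvature.*

The idea of studying the set of all totally geodesic directions comes from [FFL], where this set is analytic. Here the support of $\mu$ could a priori be fractal. Still, it has Zariski tangent spaces in the $C^\infty$ sense, and these define a local system of holomorphic Jacobi fields on each totally geodesic submanifold.

We classify this local system by Hodge theory, using the negativity of the normal bundle. Part of the argument is a version of the characterisation of Shimura curves by maximal Higgs fields [VZ]. An invariant connection, used as in Kanai's work [Ka], then shows that the support agrees to infinite order with a homogeneous model. This is accurate enough to run Ratner's shearing argument [Ra], in the form given by Einsiedler [Ei].

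### 1.4. Three model cases

Three homogeneous families of discs explain the shape of the proof:

- the complex geodesics of $\mathbb B^n$;
- the horizontal sections of the universal elliptic curve;
- the tangent lifts of complex geodesics to $\mathbb P(T\mathbb B^n)$.

Each is totally geodesic for a suitable Kähler metric, and the linear theory allows all three. The last two ambient spaces contain elliptic or rational curves. We exclude their infinitesimal versions by the Gauss equation.

### 1.5. Outline of paper

Section 2 collects preliminaries. Section 3 introduces the local system of Jacobi fields, which is classified in Section 4. Section 5 compares the support of $\mu$ with the ball. Theorem 1.3.1 is proven in Section 6, and Theorems 1.2.1 and 1.2.2 in Section 7.

## 2. Notation, terminology and recollections

### 2.1. Notations

Throughout, $X$ is admissible, with universal cover $\widetilde X$ and complex structure $J$. The Hermitian product $\langle\,,\rangle$ is linear in the first variable. The letters $c,C$ denote positive constants, and $\Delta=\operatorname{div}\nabla$. We use the following standard facts.

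- A totally geodesic subvariety $S$, with lift $\widetilde S\subset\widetilde X$, has an admissible normalisation $S'=\operatorname{Stab}(\widetilde S)\backslash\widetilde S$. The map $S'\to X$ is proper, because it does not increase the injectivity radius and the thick parts of $S'$ are compact.
- There are countably many such $S$. Indeed, $\widetilde S$ is the smallest complete totally geodesic submanifold containing the axes of some finite set of elements of $\pi_1(X)$.
- The bisectional curvature of $X$ is at most $-c$, and the normal bundle $N$ of a totally geodesic complex submanifold is parallel. Hence a holomorphic section $\sigma$ of $N^{\otimes j}$, $j\geq1$, satisfies
$$\Delta\log|\sigma|^2\geq c\quad\text{where }\sigma\neq0. \tag{2.1.1}$$
This remains true after tensoring with a bundle of non-positive curvature.

### 2.2. Leaves and invariant measures

Let $\pi:\mathcal F_k\to X$ be the bundle of unitary frames $(v_1,\dots,v_k)$, so that $\mathcal F_1=T^1X$. Let $g_t$ be parallel transport along the geodesic of $v_1$. For the natural metric on $\mathcal F_k$, the standard horizontal and vertical vector fields have bounded derivatives of every order.

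A *leaf* is a complete connected totally geodesic complex submanifold $Y\subset\widetilde X$. The set $Z_k\subset\mathcal F_k$ is closed. The group generated by $\mathrm U(k)$ and $g_t$ preserves it, and each orbit consists of the frames tangent to one leaf. By passing to a countable dense subgroup, one sees that invariant measures have ergodic decompositions. An object attached to almost every leaf is called *invariant* if it is measurable and $\pi_1(X)$-equivariant.

**Lemma 2.2.1.** *If an invariant probability measure is carried by one orbit, then the corresponding leaf covers a totally geodesic subvariety, and the measure is its normalised Liouville measure.*

*Proof.* The horizontal and vertical fields span the tangent bundle of the orbit, and they preserve both the given measure and the Liouville measure. The two measures are therefore proportional. ∎

### 2.3. Differential calculus on closed sets

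Let $Z$ be a locally closed subset of a manifold. Define $T_zZ$ as the common kernel of the differentials at $z$ of the smooth germs vanishing on $Z$. It contains every limit of directions joining two points of $Z$ which tend to $z$.

The dimension of $T_zZ$ is upper semicontinuous, so the set $Z^\circ$ where it is minimal is open in $Z$. Near a point of $Z^\circ$, a maximal set of equations with independent differentials defines a submanifold $\Sigma\supset Z$ with $T\Sigma=TZ$ along $Z$. We call $\Sigma$ an *envelope*.

**Lemma 2.3.1.** *A smooth function on $\Sigma$ which vanishes on $Z$ vanishes to infinite order along $Z$.*

*Proof.* Its first partial derivatives vanish on $Z$, by the definition of $TZ$. Now iterate. ∎

An object over $Z^\circ$ is *smooth* if it extends smoothly to local envelopes. By the lemma, identities between smooth objects can be differentiated in the directions of $TZ^\circ$. So brackets, differential forms, connections and second fundamental forms make sense on $Z^\circ$ and obey the usual identities.

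### 2.4. Hodge bundles over the disc

Let $Y$ be a leaf of dimension one. By the Ahlfors–Yau Schwarz lemma [Ya2], $Y$ is biholomorphic to the disc, and its metric is $\lambda g_P$ with $c\leq\lambda\leq C$. Here $g_P$ is the Poincaré metric of curvature $-4$.

A unit tangent vector identifies $Y$ with the standard disc in $\mathbb P(\mathbb C^2)$, on which $H=\mathrm{SU}(1,1)\cong\mathrm{SL}_2(\mathbb R)$ acts. Let $\mathfrak h$ be the Lie algebra of $H$, and let $\mathbb R^2=\{(\phi,\bar\phi)\}\subset\mathbb C^2$ be the real standard representation. Points of $\partial Y$ are lines in $\mathbb R^2$.

Let $L\subset\mathbb C^2$ be the tautological line bundle, so that $L^2=K_Y$. There is a smooth decomposition
$$\operatorname{Sym}^j\mathbb C^2=L^j\oplus L^{j-2}\oplus\dots\oplus L^{-j},$$
whose initial partial sums are holomorphic subbundles. The $H$-invariant Hermitian form has alternating signs on the summands. We measure curvature in units for which $L$ has curvature $+1$.

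Let $F$ be a holomorphic family of maximal negative subspaces of a non-degenerate Hermitian space $W$, over any complex manifold. Write $\theta(v):F\to W/F$ for its derivative. With their Hodge metrics, $F$ and $W/F\cong F^\perp$ have curvatures $\theta^*\theta$ and $-\theta\theta^*$. Over the disc, in the units above, the Schwarz lemma for matrix-valued functions gives
$$\theta\theta^*\leq1. \tag{2.4.1}$$

## 3. Jacobi fields and general properties

In Sections 3–6 we fix an ergodic invariant probability measure $\mu$ on $Z_k$, with support $Z$. The set $Z^\circ$ is invariant and open in $Z$, so it has full measure.

### 3.1. The local system

By a *Jacobi field* on a leaf $Y$ we mean a section $s$ of its normal bundle such that
$$\nabla_{Ju}s=J\nabla_us,\qquad \nabla^2_{u,v}s+R(s,u)v=0\qquad(u,v\in TY). \tag{3.1.1}$$
Such a field is holomorphic, and it is determined by its $1$-jet at one point. Put $\|s\|^2=|s|^2+|\nabla s|^2$.

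The equations (3.1.1) are the linearisations of the conditions that $\exp_z:\mathbb C^k\to X$ have complex and totally geodesic image. These conditions are smooth equations in the frame $z$, and they hold on $Z_k$. So for $\dot z\in T_zZ_k$, the normal component of the variation of $\exp_z$ is a Jacobi field. Its $1$-jet at $\pi(z)$ is the class of $\dot z$ modulo the tangent space to the orbit. Moving $\dot z$ by $\mathrm U(k)$ or $g_t$ does not change the field.

In this way $TZ^\circ$ gives an invariant family $\mathcal J$ of real vector spaces of Jacobi fields. For $s,t\in\mathcal J$, let $Q(s,t)$ be the function $\operatorname{Im}\langle s,t\rangle$ on $Y$. Up to sign, its derivative in the direction $Ju$ is the Wronskian
$$\operatorname{Re}\big(\langle\nabla_us,t\rangle-\langle s,\nabla_ut\rangle\big).$$
The Wronskian is constant along geodesics. Hence *$Q(s,t)$ is the Hamiltonian of a Killing field of $Y$.*

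Let $\mathcal I\subset\mathcal J$ be an invariant subspace. Extend evaluation to a holomorphic bundle map $e:\mathcal I_{\mathbb C}\to N$, and put $F=\ker e$. At each point of $Y$ we have a Hermitian form
$$h(a,b):=2iQ(a,\bar b)=\langle ea,eb\rangle-\langle e\bar b,e\bar a\rangle. \tag{3.1.2}$$
It follows that $F$ is $Q$-isotropic and that $h\leq0$ on $F$. Moreover, an $h$-null vector of $F$ lies in the kernel of $Q$.

### 3.2. A vanishing lemma

The next statement replaces the vanishing of sections of a negative bundle on a compact manifold. We allow an extension of $Z_k$, which is needed in Section 7.

**Lemma 3.2.1.** *Let $(\Omega,\nu)$ be a probability space with measure-preserving actions of $\mathrm U(k)$ and $g_t$, and with an equivariant map to $Z_k$. Suppose that each point determines, measurably, a pair of smooth functions $f\geq0$, $g>0$ on its leaf, up to a common constant factor, and that the pair is constant on orbits. Assume that:*

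- *$f$, $g$ and their first two derivatives are bounded by $Cg$;*
- *$\Delta\log f\geq c$ where $f>0$;*
- *on each leaf, $f$ is identically zero or its zero set has measure zero.*

*Then $f=0$ on almost every leaf.*

*Proof.* Otherwise restrict $\nu$ to the invariant set where $f\not\equiv0$. By Fubini, $f>0$ at almost every base point. For $\epsilon>0$, the leafwise gradient $\Xi$ of $\log(f+\epsilon g)$ is well defined and bounded, with bounded derivative. The derivative of $\operatorname{Re}\langle\Xi,v_1\rangle$ along $g_t$ has integral zero. Averaging over $\mathrm U(k)$ gives $\int\operatorname{div}\Xi\,d\nu=0$. On the other hand, convexity of $\log(e^x+e^y)$ gives
$$\operatorname{div}\Xi\geq \frac{f\,\Delta\log f+\epsilon g\,\Delta\log g}{f+\epsilon g}\geq\frac{cf-C\epsilon g}{f+\epsilon g}.$$
The right side converges boundedly to $c$ as $\epsilon\to0$, a contradiction. ∎

**Corollary 3.2.2.** *If $\tau\in\mathcal J^{\otimes j}$, $j\geq1$, spans an invariant line, then $e^{\otimes j}\tau=0$.*

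*Proof.* Take $f=|e^{\otimes j}\tau|^2$ and $g=\|\tau\|^2$, and use (2.1.1) and (3.1.1). ∎

### 3.3. Leaves with Killing fields

We recall a theorem of Eberlein [Eb2, §4]: an irreducible Hadamard manifold is symmetric if its isometry group is non-discrete and satisfies the *duality condition*. This condition asks that, for every geodesic $\gamma$, there be isometries $\varphi_i$ with $\varphi_i^{\pm1}x\to\gamma(\pm\infty)$.

**Proposition 3.3.1.** *Either $Q$ is constant on almost every leaf, or all leaves in $Z$ are balls of the same constant holomorphic sectional curvature.*

*Proof.* There is no invariant choice of a proper non-empty closed convex subset of $Y$. The distance to it would tend to infinity along an open set of geodesics, contradicting Poincaré recurrence.

Nor is there an invariant choice of a proper non-empty closed subset $A\subset\partial Y$. The angle between $v_1$ and the set of directions pointing to $A$ tends to $\pi$ along every geodesic not ending in $A$. By recurrence, this angle is $0$ or $\pi$ almost everywhere. By continuity on the connected unit sphere, it is then identically $0$.

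If the first alternative fails, ergodicity shows that $\operatorname{Isom}^0(Y)\neq1$ for almost every $Y$. By the two observations above, this group has no fixed point in $Y$, its limit set is $\partial Y$, and it has no fixed point in $\partial Y$. In a Gromov hyperbolic space, it follows that the pairs of endpoints of its axial elements are dense in $\partial Y\times\partial Y$. So the duality condition holds and $Y$ is symmetric. Being Kähler and negatively curved, $Y$ is a ball. Its curvature is independent of $Y$, by ergodicity and continuity. ∎

## 4. Hodge theory of Jacobi fields

In this section we determine $\mathcal J$ when $k=1$, and show that the leaves are balls when $k>1$ and $\mathcal J\neq0$.

### 4.1. Standard subspaces

**Definition 4.1.1.** Let $k=1$. An invariant subspace $\mathcal I\subset\mathcal J$ is *standard* if, on almost every leaf, it carries a representation of $H$ of the form $\mathbb R^2\otimes V$, with trivial action on $V$, such that $L\otimes V_{\mathbb C}\subset F$ and $Q$ is $H$-equivariant.

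Let $\mathcal I$ be standard. For a unit vector $z$ tangent to $Y$, let $\phi(s)\in V_{\mathbb C}$ be the $L^{-1}$-component of $s$ in the frame defined by $z$. By (3.1.2), $\langle s,t\rangle$ is a semipositive Hermitian form in $\phi(s),\phi(t)$, with constant coefficients. Its real part is definite on $V$, since a real null vector would give Jacobi fields vanishing identically. We give $V$ this Euclidean structure. In an orthonormal basis,
$$\langle s,t\rangle=\sum(\delta_{ij}+M_{ij})\,\phi_i(s)\overline{\phi_j(t)}, \tag{4.1.1}$$
where $M$ is purely imaginary and antisymmetric, and $M^2\leq1$.

The terms $\delta_{ij}$ contribute to $Q$ a constant non-degenerate form. The terms $M_{ij}$ contribute functions lying in the adjoint representation of $H$. In particular, $Q$ is constant exactly when $M=0$.

Let $N'\subset N$ be the image of $e$, and let $\operatorname{pr}$ be the orthogonal projection onto it. A holomorphic isometry preserves Chern connections. So, viewing $e$ as a map on $L^{-1}\otimes V_{\mathbb C}$, we have
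$$s=e(\phi(s)),\qquad \operatorname{pr}\nabla_zs=-\lambda^{-1/2}e\big(\overline{\phi(s)}\big),\qquad |s|^2+\lambda|\operatorname{pr}\nabla_zs|^2=2|\phi(s)|^2. \tag{4.1.2}$$
The rotation $\phi\mapsto i\phi$ therefore acts on the pair $(s,\operatorname{pr}\nabla_zs)$ by $(i,-i)$. This shows that the representation is unique and measurable.

**Theorem 4.1.2.** *Assume that $\mathcal J\neq0$. If $k>1$, the leaves in $Z$ are balls of constant holomorphic sectional curvature. If $k=1$, then $\mathcal J$ is standard.*

### 4.2. The case of a flat polarisation

**Proposition 4.2.1.** *Let $\mathcal I\neq0$ be an invariant subspace on which $Q$ is constant. Then $k=1$ and $\mathcal I$ is standard.*

*Proof.* We first show that the radical $\mathcal I_0$ of $Q|_{\mathcal I}$ is zero. Choose $x\in Y$ near which the values of $\mathcal I_0$ span a complex subbundle $N_0$. If $s\in\mathcal I_0$ vanishes at $x$, then $\nabla_us\in N_0$ at $x$. Differentiating $Q(s,t)=0$ along $u$ and $Ju$ shows that $\nabla_us\perp N_0$. Hence $s=0$.

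So $\mathcal I_0$ injects into $N_x$, with isotropic and hence totally real image. Therefore $e$ does not kill the invariant line $\det\mathcal I_0$. By Corollary 3.2.2, $\mathcal I_0=0$.

Now apply Corollary 3.2.2 to $Q^{-1}\in\mathcal I^{\otimes2}$. It says that $F$ is coisotropic. Thus $F$ is Lagrangian and $h$ is negative definite on it, so that $\mathcal I$ is a polarised variation of Hodge structure of weight one. By (3.1.2), $e$ embeds $\mathcal I_{\mathbb C}/F$ holomorphically and isometrically in $N$. Curvature decreases in subbundles, and so
$$\theta(v)\theta(v)^*\geq c|v|^2.$$
The homogeneous polynomial $\det\theta(v)$ therefore has no non-trivial zero on $T_xY$. This forces $k=1$.

Let $m=\operatorname{rank}F$, and use the units of Section 2.4. The function $u=-\log\det(\theta\theta^*)$ is bounded, and it is non-negative by (2.4.1). Since $\det\theta$ is a nowhere vanishing holomorphic section of $L^{2m}\otimes(\det F)^{-2}$, we have
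$$\Delta_Pu=C\operatorname{tr}(1-\theta\theta^*).$$
The Omori–Yau maximum principle [Ya1] gives points at which $u\to\sup u$ and $\limsup\Delta_Pu\leq0$. At these points $\theta\theta^*\to1$. Hence $u=0$, and $\theta$ is unitary.

By the equality case of the Schwarz lemma, the period map to the Siegel disc is $w\mapsto w\cdot\mathrm{Id}$ in suitable coordinates. This means that $\mathcal I=\mathbb R^2\otimes V$, with $F=L\otimes V_{\mathbb C}$ and $Q$ invariant under $H$. ∎

### 4.3. The case of a varying polarisation

Assume here that $k=1$ and that the leaves have constant curvature, which we scale to $-4$. Then $H$ acts on $Z$, preserving $\mu$. For $x\in Y$, let $p_x\in\mathfrak h$ be the infinitesimal rotation about $x$ which acts on $L_x^w$ by $iw$. The Hamiltonians of Killing fields are the affine functions of $p_x$. So we can write
$$Q_x=Q_0+W(p_x),$$
where $Q_0$ is constant and $W$ is linear.

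**Proposition 4.3.1.** *Every minimal non-zero invariant subspace $\mathcal I\subset\mathcal J$ is standard.*

*Proof.* By Proposition 4.2.1, we may assume that $W\neq0$ on $\mathcal I$.

*Step 1: the representation.* Trivialise $\mathcal I$ measurably over $Z$. The action of $H$ gives a cocycle with values in $\mathrm{PGL}_2(\mathbb R)\times\mathrm{GL}(\mathcal I)$, whose first component is the natural homomorphism. Let $\mathbf G$ be its algebraic hull [Zi, §9.2]. This is the smallest real algebraic group to which the cocycle can be reduced, and invariant tensors and subspaces are those preserved by $\mathbf G$.

By Borel density, $\operatorname{Lie}\mathbf G$ surjects onto $\mathfrak h$. By minimality, $\mathbf G$ acts irreducibly on $\mathcal I$. Hence $\mathbf G$ is reductive, and a unique simple ideal of its Lie algebra maps isomorphically onto $\mathfrak h$. This ideal defines an invariant representation $\rho$ of $\mathfrak h$ on $\mathcal I$, for which $Q$ is equivariant. Its isotypic components are invariant, so
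$$\mathcal I=\operatorname{Sym}^j\mathbb R^2\otimes V,\qquad j\geq1.$$

The adjoint representation occurs once in $\operatorname{Sym}^j\otimes\operatorname{Sym}^j$. So $W(p)=\beta(\rho(p)\,\cdot,\cdot)$ for a unique $\rho$-invariant bilinear form $\beta$. It is symmetric because $W(p)$ is skew, and non-degenerate by minimality.

Write $Q_0=\beta(I\,\cdot,\cdot)$. The endomorphism $I$ has trace zero and lies in the commutant of $\mathbf G$, which is a division algebra. Hence $I^2=-\tau^2$ for some $\tau\geq0$. Let $V_+\subset V_{\mathbb C}$ be its $i\tau$-eigenspace. We have
$$Q_x=\beta(T\,\cdot,\cdot),\qquad T=\rho(p_x)+I.$$

*Step 2: the Hodge decomposition.* Let $\mathcal I_\ell\subset\mathcal I_{\mathbb C}$ be the $i\ell$-eigenspace of $T$. On it $h=\ell b$, where $b(a,a')=-2\beta(a,\bar a')$ is a constant Hermitian form.

Corollary 3.2.2, applied to $\beta^{-1}$, gives $F^{\perp_\beta}\subset F$. Since $F$ is $Q$-isotropic,
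$$TF\subset F^{\perp_\beta}\subset F.$$
Thus $F$ is the sum of the spaces $F_\ell=F\cap\mathcal I_\ell$. For $\ell\neq0$, the space $F_{-\ell}$ is the annihilator of $F_\ell$ in $\mathcal I_{-\ell}$. By (3.1.2) and a dimension count,
$$\mathcal I_\ell=F_\ell\oplus\overline{F_{-\ell}}\qquad(\ell\neq0).$$
This sum is $h$-orthogonal. The form $h$ is negative definite on the first summand. It is positive definite on the second, where it equals $|e\,\cdot|^2$.

*Step 3: $V$ is unitary.* Take $\ell=j+\tau$, so that $\mathcal I_\ell=L^j\otimes V_+$. On this holomorphic subbundle, $b$ is the product of the metric of $L^j$ and a constant form $b_+$ on $V_+$. By Step 2, $F_\ell=L^j\otimes F_+$ for a holomorphic family $F_+$ of maximal negative subspaces of $V_+$. Moreover, up to a constant factor, $e$ embeds $L^j\otimes(V_+/F_+)$ isometrically in $N$.

By (2.4.1), this bundle has curvature at least $j-1\geq0$, so it must be zero. Hence $b_+$ is negative definite. Since $V_{\mathbb C}$ is $V_+$ or $V_+\oplus\overline{V_+}$, it has an invariant positive definite Hermitian form. This gives a homogeneous Hermitian metric on $\mathcal I_{\mathbb C}$.

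*Step 4: $j=1$.* Let $w$ be the largest integer such that $e$ does not kill $L^w\otimes V_{\mathbb C}$. Then $e$ induces a non-zero holomorphic section $e_w$ of $L^{-w}\otimes V_{\mathbb C}^*\otimes N$. Suppose that $w\geq0$. Apply Lemma 3.2.1 to $f=|e_w|^2$ and $g=\sum\|a_i\|^2$, where $(a_i)$ is an orthonormal basis for the homogeneous metric. This gives a contradiction. Therefore $L^w\otimes V_{\mathbb C}\subset F$ for all $w\geq0$.

If $j\geq3$, the alternation of signs makes $h=(j-2+\tau)b$ positive on $L^{j-2}\otimes V_+$. This is impossible, as that space lies in $F$.

If $j=2$, then (3.1.2) shows that $|s|^2$ is $H$-equivariant. A non-zero field fixed by a hyperbolic one-parameter subgroup then has constant length along its axis. In negative curvature it must vanish on the axis. Being holomorphic, it vanishes everywhere, which is absurd.

So $j=1$ and $\mathcal I$ is standard. ∎

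### 4.4. Proof of Theorem 4.1.2

By Propositions 4.2.1 and 3.3.1, it remains to treat the setting of Section 4.3. The form $Q_0$ is non-degenerate on a standard subspace, so every such subspace has an invariant complement. By Proposition 4.3.1, $\mathcal J$ is a direct sum of standard subspaces. Thus $\mathcal J=\mathbb R^2\otimes V$, with $V$ Euclidean and $L\otimes V_{\mathbb C}\subset F$.

In the frame defined by $z$, decompose the tensor $(Q_0,W)$ into weights for the geodesic flow. The flow multiplies the norm of a component of weight $w$ by $e^{wt}$. By recurrence, the components of non-zero weight vanish. So $Q$ is equivariant under almost every hyperbolic one-parameter subgroup, and hence under $H$. ∎

## 5. Comparison with the ball

In this section $k=1$ and $\mathcal J\neq0$. We put $m=\dim V$ and write $v$ for the tautological section of $\pi^*TX$ over $T^1X$. If $M\neq0$, Proposition 3.3.1 allows us to scale the metric so that $\lambda=1$, and we do so.

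### 5.1. Statement and regularity

**Theorem 5.1.1.** *We have $M^2=1$. The bundle $E=d\pi(TZ^\circ)$ is a complex subbundle of $\pi^*TX$, parallel along $TZ^\circ$. If $p$ is its complex rank, then $TZ^\circ$ has real rank $4p-1$. Finally, $R(E,E)E\subset E$, and $R|_E$ has constant holomorphic sectional curvature $-4$.*

The spectrum of $M$ is almost everywhere constant, by ergodicity. We also have uniform bounds
$$c|\phi(s)|\leq\|s\|\leq C|\phi(s)|. \tag{5.1.1}$$
The first follows from (4.1.2). The second holds because the $1$-jet of a Jacobi field is bounded by its supremum on a unit ball.

The uniformisations of the leaves are uniformly bi-Lipschitz. Together with (5.1.1), this lets the standard structure pass to limits. It therefore exists at every point of $Z^\circ$, with the same spectrum of $M$. In particular, $N'$ has constant rank. If $M=0$, then (4.1.2) gives
$$|\operatorname{pr}\nabla_zs|^2=\lambda^{-1}|s|^2\qquad(s\in\mathcal J). \tag{5.1.2}$$
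So $\lambda$ is smooth on $Z^\circ$ in all cases. By (4.1.2), so is the infinitesimal rotation of $\mathcal J$, whose leafwise derivatives give the rest of the representation. Hence $V$, $\phi$ and $M$ are smooth.

We identify $s\in\mathcal J$ with the vector $(s,\nabla_zs)\in T_zZ$. This makes $\mathcal J$ a complement to the orbits, invariant under rotations and under $g_t$.

### 5.2. Variation of the Poincaré metric

**Proposition 5.2.1.** *The form $d\lambda$ vanishes on $\mathcal J$.*

*Proof.* We may assume that $M=0$. We first show that the second fundamental form $B$ of $Z^\circ\subset T^1X$ is bounded. It takes values in $\mathcal N=T(T^1X)/TZ^\circ$. It is bounded when one argument is tangent to an orbit, because the orbits are spanned by ambient vector fields with bounded derivatives. If $\varphi$ is a rotation, or is $g_t$ with $|t|\leq1$, then
$$B(d\varphi\,a,d\varphi\,b)=d\varphi\,B(a,b)+O(|a||b|). \tag{5.2.1}$$

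Let $\xi,\eta\in\partial Y$ be the endpoints of the geodesic of $z$. By the Morse lemma, this geodesic stays within a uniform distance of the Poincaré geodesic with the same endpoints. By (5.1.1), $\xi\otimes V$ and $\eta\otimes V$ are therefore the stable and unstable parts of $\mathcal J$, and
$$|dg_n\,a|\,|dg_n\,b|\leq C|a||b|\qquad(a\in\xi\otimes V,\ b\in\eta\otimes V,\ n\in\mathbb Z).$$
So $TZ^\circ$ is compatible with the Anosov splitting, and $\mathcal N$ is uniformly hyperbolic.

By (5.2.1), the vectors $x_n=B(dg_n\,a,dg_n\,b)$ satisfy $x_{n+1}=dg_1\,x_n+O(|a||b|)$. If $z$ is recurrent in both directions, they are bounded along sequences $n\to\pm\infty$. Solve this relation from the future for the unstable component, and from the past for the stable one. Summing the geometric series gives $|B(a,b)|\leq C|a||b|$. Recurrent points are dense in $Z^\circ$, so this bound holds everywhere.

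Now take three points of $\partial Y$ equally spaced as seen from $\pi(z)$. The six oriented geodesics joining them pass within a uniform distance of $\pi(z)$, and the six lines $\xi\otimes\eta$ span $\mathbb R^2\otimes\mathbb R^2$. By (5.2.1), $B$ is bounded.

By (5.1.1), $\mathcal J\subset N\oplus N$ is the graph of a uniformly bounded map $N'\to N$. By (5.1.2), $\lambda$ is a fixed smooth function of this graph. The bound on $B$ thus implies that $d\lambda$ is bounded.

Let $\kappa$ be the curvature of the leaf. Liouville's equation reads $\kappa+\frac12\Delta\log\lambda=-4\lambda^{-1}$. A normal variation of a totally geodesic submanifold does not change its metric to first order. Differentiating along $s\in\mathcal J$, we find that $f=d\log\lambda(s)$ satisfies $\Delta_Pf=8f$ on $Y$. Its mean over the Poincaré circle of radius $t$ about $x$ is therefore $f(x)\cosh2t$. But $|f|\leq C\|s\|=O(e^t)$ on this circle. Hence $f=0$. ∎

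### 5.3. Structure equations

The Poincaré metrics define a smooth action of $H$ on $Z^\circ$, preserving the finite measure $\lambda^{-1}\mu$. By Proposition 5.2.1, it preserves the splitting $TZ^\circ=\mathfrak h\oplus\mathcal J$. Let $a_t$ be its geodesic flow. By recurrence, a continuous $a_t$-invariant tensor has no component of non-zero weight.

We construct an $a_t$-invariant metric connection $D$ on $V$. The two weight spaces of $\mathcal J$ are copies of $V$. Pair them by the metric of $V$, and use the Killing form on $\mathfrak h$. This gives an $a_t$-invariant pseudo-Riemannian metric on $TZ^\circ$. Project its Levi-Civita connection to one copy of $V$, and average the result with its metric adjoint. We use this connection in the directions of $\mathcal J$, and the action of $H$ in the directions of $\mathfrak h$.

Extend $\phi$ by zero on $\mathfrak h$. Extend the Maurer–Cartan form $\left(\begin{smallmatrix}i\vartheta&\alpha\\ \bar\alpha&-i\vartheta\end{smallmatrix}\right)$ of the orbits by zero on $\mathcal J$. Then
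$$D\phi+i\vartheta\wedge\phi+\alpha\wedge\bar\phi=0,\qquad DM=0. \tag{5.3.1}$$
Indeed, both left sides vanish on contraction with $\mathfrak h$, by construction. What remains are $a_t$-invariant tensors $\Lambda^2\mathcal J\to\mathcal J$ and $\mathcal J\to\operatorname{End}V_{\mathbb C}$, all of whose weights are odd.

The $2$-forms
$$\mathcal A=d\alpha+2i\vartheta\wedge\alpha,\qquad \mathcal B=i\,d\vartheta+\alpha\wedge\bar\alpha$$
also vanish on contraction with $\mathfrak h$. By (4.1.1), the Kähler form of $X$ pulls back to
$$\tfrac i2\Big(\lambda\,\alpha\wedge\bar\alpha+\sum(\delta_{ij}+M_{ij})\,\phi_i\wedge\bar\phi_j\Big).$$
This form is closed. The coefficient of $\bar\alpha$ in its differential gives the first formula below; recall that $\lambda=1$ unless $M=0$. The second formula then follows from $d^2\alpha=0$:
$$\mathcal A=\sum M_{ij}\,\phi_i\wedge\phi_j,\qquad \mathcal B=-\sum M_{ij}\,\phi_i\wedge\bar\phi_j. \tag{5.3.2}$$

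**Lemma 5.3.1.** *We have $M^2=1$.*

*Proof.* The curvature $R^D$ of $D$ commutes with $M$. Differentiating (5.3.1) gives
$$(R^D+\mathcal B)\wedge\phi+\mathcal A\wedge\bar\phi=0.$$
Let $\Pi$ be the spectral projector of $M$ for an eigenvalue $\varkappa$. Regard $\phi,\bar\phi$ as independent coordinates on $\mathcal J_{\mathbb C}$. Take $a,b\in\mathcal J_{\mathbb C}$ killed by both $\bar\phi$ and $\Pi\phi$. Take $a'$ with $\phi(a')=0$ and $\Pi\bar\phi(a')\neq0$. Applying $\Pi$ to the identity and evaluating on $(a,b,a')$ gives $\mathcal A(a,b)=0$.

So the bilinear form $(M_{ij})$ vanishes on $\ker\Pi$. This form pairs the eigenspaces of opposite non-zero eigenvalues non-degenerately. Hence every non-zero eigenvalue of $M$ is $\pm\varkappa$. As $\varkappa$ was arbitrary, $M^2$ is scalar.

Suppose that $M^2<1$. Then $\alpha,\phi_1,\dots,\phi_m$ is a complex coframe of $E=\mathbb Cv\oplus N'$. Give $E$ the connection induced from $\pi^*TX$, for which the $E$-valued form $d\pi$ is closed. The second fundamental form of $E$ is symmetric, hence complex bilinear. So the Gauss equation shows that $E$ has negative bisectional curvature. In particular, the curvature of $\det E$ is definite on $\mathcal J\cong N'$.

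Put $\Phi=\alpha\wedge\phi_1\wedge\dots\wedge\phi_m$, a local frame of $\det E^*$, and write $\nabla\Phi=\sigma\otimes\Phi$. By (5.3.1) and (5.3.2),
$$\sigma\wedge\Phi=d\Phi=-(m+2)\,i\vartheta\wedge\Phi.$$
Thus $\sigma+(m+2)i\vartheta$ is a combination of $\alpha$ and the $\phi_j$. Its real part is $d\log|\Phi|=-\frac12d\log\lambda$. By Proposition 5.2.1, it equals $f\alpha$ for some function $f$, and $f=0$ if $M\neq0$. In either case $f\mathcal A=0$, and so
$$d\sigma|_{\mathcal J}=-(m+2)\,\mathcal B.$$
This form is not definite, because $M$ has trace zero. We have reached a contradiction. ∎

### 5.4. Proof of Theorem 5.1.1

By Lemma 5.3.1, $\lambda=1$ and $N'$ has complex rank $m/2$. So $E=\mathbb Cv\oplus N'$ has rank $p=1+m/2$, and $TZ^\circ$ has real rank $2m+3=4p-1$. By (4.1.2), the map $w\mapsto\nabla_wv$ identifies the vertical bundle $\ker d\pi\subset TZ^\circ$ with $\mathbb RJv\oplus N'$.

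For a vertical field $w$ and any field $a$ on $Z^\circ$, we have $\nabla_w\,d\pi(a)=d\pi[w,a]\in E$. Hence the orthogonal projector $P$ onto $E$ satisfies $\nabla_wP=0$. The curvature of $\pi^*TX$ vanishes on contraction with $w$, so
$$\nabla_w\nabla_aP=\nabla_{[w,a]}P.$$
This says that the second fundamental form $\mathrm{II}:\operatorname{Sym}^2E\to E^\perp$ is parallel in vertical directions.

Let $\Psi$ be a symmetric tensor on $E$, parallel in vertical directions, with $\Psi(v,\dots,v)=0$. Repeated vertical differentiation replaces the arguments, one at a time, by arbitrary vectors of $E$. So $\Psi=0$.

This applies to $\mathrm{II}$, since $v$ is parallel along the geodesic flow. Therefore $E$ is parallel, and $R(E,E)E\subset E$. It also applies to the quartic form $R(u,Ju,Ju,u)+4|u|^4$, since the leaves have curvature $-4$. This gives the last assertion. ∎

## 6. Classification of invariant measures

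Until Section 6.3 we keep the assumptions of Section 5.

### 6.1. The approximate homogeneous structure

Let $\widehat Z\subset\mathcal F_p$ be the set of frames $(v_1,\dots,v_p)$ with $v_1\in Z^\circ$ which span $E_{v_1}$. The standard vertical and horizontal fields on $\mathcal F_p$ are indexed by
$$\mathfrak g=\mathfrak u(p)\oplus\mathbb C^p=\mathfrak{su}(1,p).$$
We write $z\exp\xi$ for the time-one flow of $\xi\in\mathfrak g$. By Theorem 5.1.1, these fields satisfy the commutation relations of $\mathfrak g$ at every point of $\widehat Z$, and hence of its closure.

Locally, $\widehat Z$ is $Z^\circ\times\mathrm U(p-1)$. Its tangent spaces thus have dimension $(4p-1)+(p-1)^2=\dim\mathfrak g$. Since $E$ is parallel, they are contained in the span of the fields of $\mathfrak g$, and so they are equal to it.

The horizontal fields along $\mathbb Cv_1$ generate an action of $H$ on $\widehat Z$, in which $a_t$ is the frame flow. It commutes with the group $K=\mathrm U(p-1)$ fixing $v_1$. As an $H$-module,
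$$\mathfrak g=\mathfrak h\oplus\mathfrak k\oplus(\mathbb R^2)^{2p-2}.$$
Let $e^\Lambda$ be a Lipschitz constant for the maps $a_t$, $|t|\leq1$. Fix an integer $d>\max(\Lambda,2)$.

**Lemma 6.1.1.** *Let $x,y\in\widehat Z$ and $r\in(\mathbb R^2)^{2p-2}$ satisfy $\operatorname{dist}(y,x\exp r)\leq C_0|r|^d$. If $\gamma\in H$ and $\|\gamma\||r|\leq1$, then*
$$\operatorname{dist}\big(y\gamma,\ x\gamma\exp(\operatorname{Ad}(\gamma^{-1})r)\big)\leq C(\|\gamma\||r|)^d,$$
*where $C$ depends on $C_0$ but not on $x,y,r,\gamma$.*

*Proof.* The field $(a_t)_*\xi-\operatorname{Ad}(a_{-t})\xi$ vanishes on $\widehat Z$. The fields of $\mathfrak g$ are tangent to $\widehat Z$, so all its iterated derivatives along them vanish on $\widehat Z$ as well. Hence the integral curves of $(a_t)_*\xi$ and $\operatorname{Ad}(a_{-t})\xi$ through a point of $\widehat Z$ have the same Taylor series. The bounds on the derivatives of $R$ then give, uniformly in $z\in\widehat Z$, $|t|\leq1$ and $|\xi|\leq1$,
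$$\operatorname{dist}\big(z\exp(\xi)a_t,\ za_t\exp(\operatorname{Ad}(a_{-t})\xi)\big)\leq C|\xi|^d.$$

Rotations are isometries and act exactly on the fields of $\mathfrak g$. By the Cartan decomposition, it suffices to treat $\gamma=a_t$ with $t\geq0$. Let $\epsilon_t$ be the distance to be estimated. We have $\epsilon_0\leq C_0|r|^d$ and
$$\epsilon_{t+t'}\leq e^\Lambda\epsilon_t+C(e^t|r|)^d\qquad(0\leq t'\leq1).$$
Since $d>\Lambda$, summation gives the result. ∎

### 6.2. Shearing

Lift $\mu$ to $\widehat Z$ using Haar measure on $K$, and choose an $H$-ergodic component $\widehat\mu$ which projects to $\mu$. Let $\mathfrak s\subset\mathfrak g$ be the set of fields whose flow preserves $\widehat\mu$. Equivalently, $\xi\in\mathfrak s$ if $\int\xi f\,d\widehat\mu=0$ for all $f\in C_c^\infty(\mathcal F_p)$. So $\mathfrak s$ is a subalgebra containing $\mathfrak h$. Choose an $H$-invariant complement $\mathfrak r\subset(\mathbb R^2)^{2p-2}$ to $\mathfrak s+\mathfrak k$.

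Fix two opposite unipotent subgroups of $H$. Both are ergodic, by Moore's theorem [Zi, §2.2]. Choose a compact set $\mathcal K\subset\widehat Z\cap\operatorname{supp}\widehat\mu$ of measure greater than $9/10$, on which their Birkhoff averages converge uniformly for each $f\in C_c(\mathcal F_p)$.

**Lemma 6.2.1.** *There are no sequences $x_i,y_i\in\mathcal K$, $k_i\to1$ in $K$ and $r_i\to0$ in $\mathfrak r\setminus\{0\}$ such that $\operatorname{dist}(y_ik_i,x_i\exp r_i)=O(|r_i|^d)$.*

*Proof.* Suppose that there are. After passing to a subsequence, one of the two unipotent subgroups $u_t$ satisfies
$$\operatorname{Ad}(u_{-t})r_i=r_i+t|r_i|\zeta_i,\qquad \zeta_i\to\zeta\in\mathfrak r\setminus\{0\}.$$
Fix a small $\delta>0$ and put $T_i=\delta/|r_i|$. For $f\in C_c^\infty(\mathcal F_p)$ and $0\leq t\leq T_i$, Lemma 6.1.1 gives
$$f(y_iu_tk_i)=f(x_iu_t)+t|r_i|\,(\zeta_if)(x_iu_t)+O(\delta^2+|r_i|).$$
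Average over $[0,T_i]$ and let $i\to\infty$. Both averages of $f$ tend to $\int f\,d\widehat\mu$. By partial integration, the average of the remaining term tends to $\frac\delta2\int\zeta f\,d\widehat\mu$. Hence $\int\zeta f\,d\widehat\mu=O(\delta)$ for every small $\delta$. So $\zeta\in\mathfrak s\cap\mathfrak r$, which is absurd. ∎

**Proposition 6.2.2.** *There is an orbit $\mathcal O\subset\operatorname{supp}\widehat\mu$ of the flows of $\mathfrak s$ such that $\widehat\mu(\mathcal OK)>0$.*

*Proof.* Cover $\mathcal K$ by finitely many envelopes $\Sigma$ of $\widehat Z$. Project the fields of $\mathfrak g$ onto $T\Sigma$, and denote the resulting flows by $\exp_\Sigma$. By Lemma 2.3.1, $x\exp_\Sigma r$ and $x\exp r$ differ by $O(|r|^d)$ for $x\in\mathcal K$. For small elements of $\mathfrak s$ or $\mathfrak k$, the two flows agree on $\operatorname{supp}\widehat\mu$ near $\mathcal K$, because the trajectories stay in $\widehat Z$.

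Fix a small ball $U\subset\mathfrak s$ about $0$. Let $\mathcal K'$ be the set of $x\in\mathcal K$ such that $x\exp\sigma\in\mathcal K$ for at least three quarters of the $\sigma\in U$. It has positive measure, by Fubini. Choose $x_0\in\mathcal K'$ in the support of $\widehat\mu|_{\mathcal K'}$, and let $\mathcal O$ be its orbit.

Suppose that $\widehat\mu(\mathcal OK)=0$. Then there are points $y\in\mathcal K'$, arbitrarily close to $x_0$, such that $y\exp\sigma\notin\mathcal OK$ for almost every $\sigma\in\mathfrak s$. Let $\mathfrak k'$ be a complement to $\mathfrak s\cap\mathfrak k$ in $\mathfrak k$. Since $\mathfrak g=\mathfrak s\oplus\mathfrak k'\oplus\mathfrak r$, the implicit function theorem in $\Sigma$ solves
$$y\exp(\sigma')\,k=x_0\exp(\sigma)\exp_\Sigma(r),\qquad \sigma'\in\mathfrak s,\quad k\in\exp\mathfrak k',\quad r\in\mathfrak r,$$
for every $\sigma\in U$.

As $y\to x_0$, the solution $(\sigma',k,r)$ converges to $(\sigma,1,0)$ in the $C^1$ topology. So we can choose $\sigma$ such that $x_0\exp\sigma\in\mathcal K$ and $y\exp\sigma'\in\mathcal K\setminus\mathcal OK$. Then $r\neq0$, and this contradicts Lemma 6.2.1. ∎

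### 6.3. Proof of Theorem 1.3.1

*The case $\mathcal J=0$.* Each orbit in $Z^\circ$ is open in an envelope, so it has positive measure. Ergodicity and Lemma 2.2.1 give the result, with $\dim S=k$.

*The case $\mathcal J\neq0$, $k=1$.* The subalgebra $\mathfrak s\subset\mathfrak{su}(1,p)$ contains the standard $\mathfrak{su}(1,1)$. By the classification of connected groups of isometries of the ball [CG], after conjugating by $K$ we have
$$\mathfrak{su}(1,l)\subset\mathfrak s\subset\mathfrak{su}(1,l)+\mathfrak k$$
for some $l$, with the standard embedding.

The commutation relations hold along $\mathcal O$, so $\mathcal O$ is an immersed manifold with tangent space $\mathfrak s$. Its projection to $X$ has constant rank. The image of the differential is the span of $v_1,\dots,v_l$, which is parallel along $\mathcal O$. Hence $\mathcal O$ projects onto a complete immersed totally geodesic complex submanifold $S$, of dimension $l$ and holomorphic sectional curvature $-4$. By Proposition 6.2.2 and ergodicity, $\mu(T^1S)=1$.

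The image of $\widehat\mu$ in $\mathcal F_l$ is invariant under $\mathrm U(l)$ and $g_t$. So for almost every frame, almost every unit vector in its span is tangent to $S$. Since $S$ has countably many branches through each point, the frame itself is tangent to $S$. By Lemma 2.2.1, $S$ has finite volume and $\mu$ is its normalised Liouville measure.

*The case $\mathcal J\neq0$, $k>1$.* By Theorem 4.1.2 the leaves are balls, so every tangent vector of a leaf lies in a complex geodesic. Hence $\mu$ projects to an invariant measure $\mu_1$ on $Z_1$. By the previous cases and countability, $\mu_1$ is a countable convex combination of Liouville measures of totally geodesic subvarieties. Those of dimension greater than one have constant holomorphic sectional curvature.

Let $S$ occur with positive weight. By $\mathrm U(k)$-invariance, the frames tangent to $S$ have positive measure for $\mu$, and so they have full measure. Every other subvariety which occurs is therefore contained in $S$. By symmetry, $S$ is the only one. ∎

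## 7. Finiteness of totally geodesic subvarieties

Let $Y_i$ be totally geodesic subvarieties of dimension $k$, and let $\mu_i$ be their invariant probability measures on $Z_k$. To apply Theorem 1.3.1, we show that mass neither escapes to infinity nor concentrates on an unrelated subvariety.

### 7.1. Preliminaries

**Lemma 7.1.1.** *The sequence $(\mu_i)$ is tight.*

*Proof.* Outside a compact set, $X$ is a finite disjoint union of cusps [Eb1]. Each is the quotient of a horoball $\{b\leq0\}$ by a group preserving the Busemann function $b$. The Hessian of $b$ is bounded and non-negative, and it is at least $c$ on $\ker db$. So $\Delta b\geq c$ on $Y_i$.

Put $\chi=\min(-b/T,1)$ in the cusp and $\chi=0$ elsewhere. Integrating by parts on the complete finite-volume manifold $Y_i'$ gives
$$c\,\mu_i\{b\leq-T\}\leq\int\chi\,\Delta b\,d\mu_i=-\int\nabla\chi\cdot\nabla b\,d\mu_i\leq\frac1T.\qquad∎$$

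**Lemma 7.1.2.** *Suppose that $\mu_i\to\mu$. Let $S$ be a totally geodesic subvariety which contains no $Y_i$, and which has dimension $k$ or constant holomorphic sectional curvature. Then $\mu$ gives no mass to the frames tangent to $S$.*

*Proof.* Let $\iota:\mathcal F_k(S')\to\mathcal F_k$ be the natural proper equivariant immersion. By the assumption on $S$, its image lies in $Z_k$. A neighbourhood $\mathcal U$ of the zero section in the normal bundle of $\iota$ maps to $\mathcal F_k$ by a local diffeomorphism. Pull back the measures $\mu_i$ and the standard vector fields to $\mathcal U$.

The fields are tangent to the zero section, so they lift smoothly to the real blow-up of $\mathcal U$ along it. The measures lift too, since $Y_i\not\subset S$ implies that they give it no mass. Take a weak limit of the lifts and restrict it to the boundary $\Omega$ of the blow-up, which is the bundle of normal rays. We obtain an invariant measure $\nu$ on $\Omega$ lying above $\iota^*\mu$. Dividing by the cardinality of the fibres of $\iota$, which is constant on orbits, makes $\nu$ finite. Its mass is then the one in the statement.

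A ray in the support of $\nu$ is a limit of directions joining two points of $Z_k$. So it is represented by a vector of $T_zZ_k$, and it defines a Jacobi field. Let $s$ be the component of this field normal to $S'$. Then $s$ is a non-zero Jacobi field, which up to a positive factor depends only on the orbit of the ray. Lemma 3.2.1, with $f=|s|^2$ and $g=\|s\|^2$, shows that $\nu=0$. ∎

### 7.2. Proof of Theorems 1.2.1 and 1.2.2

Let $(Y_i)$ be as in Theorem 1.2.2(1). By Lemma 7.1.1, any subsequence has a further subsequence of constant dimension $k<\dim X$ along which $\mu_i$ converges to an invariant probability measure $\mu$.

By Theorem 1.3.1, each ergodic component of $\mu$ is associated with a totally geodesic subvariety $S$, of dimension $k$ or of constant holomorphic sectional curvature. There are countably many possible $S$, and Lemma 7.1.2 shows that each strict one has weight zero. So almost every component has $S=X$. Therefore $\mu$ projects to the normalised volume of $X$. Since $\dim X>k$, the holomorphic sectional curvature of $X$ is constant, and $X$ is a ball quotient.

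The $Y_i$ do not lie in finitely many strict totally geodesic subvarieties, so $X$ has infinitely many maximal ones. By [BU, Theorem 1.2.1], $X$ is arithmetic. This proves Theorem 1.2.2(1). A sequence of distinct maximal subvarieties satisfies its hypothesis, and Theorem 1.2.1 follows.

We prove Theorem 1.2.2(2) by induction on $\dim X$, and we may assume that $X$ is not in the family. If the family lies in finitely many strict totally geodesic subvarieties, we apply the induction hypothesis to their normalisations, which map properly to $X$. Otherwise, by countability, the family contains a sequence as in (1). Its union is then dense in $X$, and $X$ is an arithmetic ball quotient. ∎
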